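\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Fixed points of mixed projection body operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $1\leq i<n/2$, balls are the only convex bodies in $\R^n$ that the second mixed projection operator $\Pi_i^2$ fixes up to homothety. No regularity and no closeness to a ball is assumed. More generally, for $i+j<n$ the normalized iterates of $\Pi_i\Pi_j$ converge to the unit ball exponentially and uniformly in the initial body, and uniform convergence fails for every other pair $(i,j)$. The proof rests on a non-collapsing estimate derived from the area measures of lower-dimensional balls.
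\end{abstract}
\maketitle

\section{Introduction}

The question of which convex bodies are reproduced by the projection body operator $\Pi$ grew out of Petty's problem \cite{Pet71} of minimizing the volume of $\Pi K$ among bodies $K$ of given volume. Schneider \cite{Sch87} observed that a minimizer $K$ must be homothetic to $\Pi^2K$, and Lutwak \cite{Lut90} carried the extremal problem over to projection bodies of lower order. For $1\leq i\leq n-1$, the projection body of order $i$ of a compact convex set $K\subset\R^n$ has the support function
\[
h_{\Pi_iK}(u)=c_{n,i}\,V_i(K|u^{\perp}),\quad u\in\Sph .
\]
Here $V_i$ is the $i$-th intrinsic volume, $K|u^\perp$ is the orthogonal projection of $K$ onto $u^\perp$, and $c_{n,i}$ is chosen so that $\Pi_i$ fixes the unit ball $\B$. The second mixed projection problem asks for all convex bodies with
\begin{equation}\label{eq:fixed}
\Pi_i^2K=cK+x\quad\text{for some }c>0,\ x\in\R^n;
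\end{equation}
see \cite[Problems 4.5 and 4.6]{Gar06} and \cite{Iva17}. For $i\leq n-2$, balls are expected to be the only solutions.

For $i=1$ the operator is Minkowski linear, and the problem is solved by expansion in spherical harmonics; see \cite{Sch77,Kid06}. For $i=n-1$, where $\Pi_i=\Pi$, all ellipsoids are solutions. In that case Weil \cite{Wei71} determined the polytopal solutions, while Saroglou--Zvavitch \cite{SZ17} and Ivaki \cite{Iva18} proved local uniqueness near the ball.

For $2\leq i\leq n-2$, Ivaki \cite{Iva17} showed that \eqref{eq:fixed} has no solutions other than balls in a $C^2$ neighborhood of $\B$. Ortega-Moreno and Schuster \cite{OS21} extended this to a class of even Minkowski valuations, Ortega-Moreno \cite{Ort23} proved convergence of the iterates near the ball, and Brauner and Ortega-Moreno \cite{BO25} treated further valuations, among them the mean section operators. All of these theorems are local. The analogous problem for the intersection body operator was solved globally by Milman, Shabelman and Yehudayoff \cite{MSY25} by Steiner symmetrization. We know of no global result on \eqref{eq:fixed} for any $2\leq i\leq n-2$.

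Our starting point is the non-collapsing estimate of Hu and Ivaki \cite{HI25} for the capillary $L_p$-Christoffel--Minkowski problem. They use the description, due to Goodey, Kiderlen and Weil \cite{GKW11}, of the $l$-th area measure of an $m$-dimensional body. For $m\leq l$ this measure vanishes away from a great subsphere, and for $m>l$ it has a pole of order $l$ along that subsphere. Neither behavior is compatible with two-sided bounds on the density, so such bounds exclude collapse. Unlike the gradient estimate in \cite{GX18}, the argument never differentiates the density. We apply this dichotomy to the operators $\Pi_i$, which turn zonoids into Minkowski averages of $(n-i)$-dimensional balls. The two cases of the dichotomy, for the measure of order $j$, then become $i+j\geq n$ and $i+j<n$.

\begin{theorem}\label{thm:main}
Let $i,j\geq1$ and $i+j<n$. Suppose $K\subset\R^n$ is a compact convex set with $\dim K\geq j$, and let $K_N$ be the dilate of $(\Pi_i\Pi_j)^NK$ with mean width $2$. Then
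\begin{equation}\label{eq:rate}
\max_{\Sph}|h_{K_N}-1|\leq C\Bigl(1-\frac1{(n-1)^2}\Bigr)^{N}\quad\text{for all }N\geq1,
\end{equation}
where $C$ depends only on $n$. If $(\Pi_i\Pi_j)^NK$ is homothetic to $K$ for some $N\geq1$, then $K$ is an $n$-dimensional ball.

In particular, for $1\leq i<n/2$, balls are the only convex bodies that satisfy \eqref{eq:fixed}, and the only convex bodies $K$ that are homothetic to $\Pi_i^NK$ for some $N\geq 1$.
\end{theorem}

Thus, for each order $i$, the problem is settled in all dimensions $n\geq 2i+1$. The condition $i+j<n$ is exactly the one under which uniform convergence holds.

\begin{theorem}\label{thm:sharp}
Let $1\leq i,j\leq n-1$ and $i+j\geq n$. For every $N\geq 1$, the ratio of the circumradius to the inradius of $(\Pi_i\Pi_j)^NK$ is unbounded as $K$ ranges over the convex bodies in $\R^n$. If $i+j=n$, then every $j$-dimensional ball $K$ is homothetic to $\Pi_i\Pi_jK$.
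\end{theorem}

Theorem \ref{thm:sharp} does not produce a full-dimensional solution of \eqref{eq:fixed}. We do not classify those solutions for $i\geq n/2$.

Theorem \ref{thm:main} also yields sharp isoperimetric inequalities. Write $w_l(K)=V_l(K)/V_l(\B)$.

\begin{corollary}\label{cor:ineq}
Let $i,j\geq1$ and $i+j<n$. Every convex body $K\subset\R^n$ satisfies
\[
w_{j+1}(\Pi_iK)^{\frac1{j+1}}\geq w_{i+1}(K)^{\frac{i}{i+1}},
\]
with equality if and only if $K$ is a ball.
\end{corollary}

For $i=j$ this is the inequality conjectured by Lutwak \cite{Lut90}, who proved it for $i=1$ and showed that it follows from the inequality conjectured by Petty. Our proof does not use the latter.

Section \ref{sec:prelim} collects the facts on zonoids and the two affine inequalities that we need. In Section \ref{sec:noncollapsing} we prove the non-collapsing estimates. In Section \ref{sec:contraction} we show that the operators contract the logarithms of suitable $L^q$ norms of area measures. The proofs of the results above are completed in Section \ref{sec:convergence}.

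\section{Preliminaries}\label{sec:prelim}

A convex body is a compact convex set with nonempty interior. We refer to \cite{Sch14} for the standard facts recalled below. Constants denoted by $c$ and $C$ are positive and, unless stated otherwise, depend only on $n$.

\begin{enumerate}[(1)]
\item \textbf{Spheres and Grassmannians.} Let $\sigma$ be the uniform probability measure on $\Sph$, and let $\|\cdot\|_q$ be the norm of $L^q(\sigma)$. We set $q'=q/(q-1)$ and identify an absolutely continuous measure with its density with respect to $\sigma$. The Grassmannian $G(n,m)$ carries its invariant probability measure. For $E\in G(n,m)$, let $P_E$ be the orthogonal projection onto $E$, let $\sigma_E$ be the uniform probability measure on $\Sph\cap E$, and put
\[
R\varphi(E):=\int\varphi\,d\sigma_E,\quad\varphi\in C(\Sph).
\]

\item \textbf{Area measures.} We normalize the area measures by $S_l(\B,\cdot)=\sigma$. Then $S_l(K,\cdot)$ has total mass $w_l(K)$, which is positive if and only if $\dim K\geq l$, and
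\[
w_{l+1}(K)=\int h_K\,dS_l(K,\cdot).
\]
The measure $S_l(K,\cdot)$ is weakly continuous in $K$, and $S_1(K,\cdot)$ is Minkowski linear. If $h_K$ is of class $C^2$, the density of $S_l(K,\cdot)$ is the normalized elementary symmetric function $H_l$ of the principal radii of curvature.

\item \textbf{Consequences of the Alexandrov--Fenchel inequality.} The function $w_l^{1/l}$ is concave with respect to Minkowski addition, and for $1\leq l\leq n$,
\begin{equation}\label{eq:AF}
w_1(K)^{\frac{n-l}{n-1}}\,w_n(K)^{\frac{l-1}{n-1}}\leq w_l(K)\leq w_1(K)^l.
\end{equation}
For convex bodies $K,M$ and $1\leq l\leq n-1$,
\begin{equation}\label{eq:Minkowski}
\int h_M\,dS_l(K,\cdot)\geq w_{l+1}(K)^{\frac l{l+1}}\,w_{l+1}(M)^{\frac1{l+1}},
\end{equation}
with equality if and only if $K$ and $M$ are homothetic; see \cite[Secs. 7.3, 7.4, 7.6]{Sch14}.

\item \textbf{Zonoids.} Let $\alpha:=\int|\ip uv|\,d\sigma(v)$, which does not depend on $u\in\Sph$. A finite even measure $\nu$ generates the zonoid $Z_\nu$ with
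\[
h_{Z_\nu}(u):=\frac1\alpha\int|\ip uv|\,d\nu(v).
\]
Thus $Z_\sigma=\B$ and $w_1(Z_\nu)=\nu(\Sph)$. If $\nu$ is a probability measure, then $Z_\nu$ has mean width $2$ and lies in $\alpha^{-1}\B$. By the Cauchy--Kubota formula,
\begin{equation}\label{eq:Pi}
h_{\Pi_lK}(u)=\frac1\alpha\int|\ip uv|\,dS_l(K,v).
\end{equation}
The operator $\Pi_l$ is continuous, translation invariant, monotone under inclusion and homogeneous of degree $l$.
\end{enumerate}

\begin{definition}
For an even probability measure $\nu$ with $w_l(Z_\nu)>0$, define the even probability measure
\[
T_l\nu:=\frac{S_l(Z_\nu,\cdot)}{w_l(Z_\nu)}.
\]
We denote by $\cM_m$ the set of measures $\int_{G(n,m)}\sigma_E\,d\rho(E)$, where $\rho$ is a Borel probability measure on $G(n,m)$.
\end{definition}

By \eqref{eq:Pi}, $Z_{T_l\nu}$ is the dilate of $\Pi_lZ_\nu$ with mean width $2$.

For $v=(v_1,\dots,v_l)\in(\R^n)^l$, let $[v]$ be the $l$-dimensional volume of the parallelepiped spanned by $v_1,\dots,v_l$. If $[v]>0$, set $E_v:=\{v_1,\dots,v_l\}^\perp\in G(n,n-l)$.

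\begin{lemma}\label{lem:zonoid}
Let $1\leq l\leq n-1$, and define $b_l$ by $b_l\int[v]\,d\sigma^{\otimes l}(v)=1$. For every finite even measure $\nu$ and every $\varphi\in C(\Sph)$,
\begin{equation}\label{eq:zonoid}
\int\varphi\,dS_l(Z_\nu,\cdot)=b_l\int_{\{[v]>0\}}R\varphi(E_v)\,[v]\,d\nu^{\otimes l}(v).
\end{equation}
In particular, $T_l\nu\in\cM_{n-l}$ whenever $T_l\nu$ is defined.
\end{lemma}

\begin{proof}
This is a case of the formula for the mixed area measure of zonoids \cite[Sec. 5.3]{Sch14}:
\[
\int\varphi\,dS(Z_{\nu_1},\dots,Z_{\nu_{n-1}},\cdot)=c\int\frac{\varphi(\xi)+\varphi(-\xi)}2\,[v_1,\dots,v_{n-1}]\,d\nu_1\cdots d\nu_{n-1},
\]
where $\xi$ is a unit vector orthogonal to $v_1,\dots,v_{n-1}$. Take $\nu_1=\dots=\nu_l=\nu$ and let the remaining measures be $\sigma$. Fix linearly independent $v_1,\dots,v_l$ and put $E=E_v$. Then $\xi\in E$ and
\[
[v_1,\dots,v_{n-1}]=[v_1,\dots,v_l]\,[P_Ev_{l+1},\dots,P_Ev_{n-1}].
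\]
Integration over $v_{l+1},\dots,v_{n-1}$ produces an $O(E)$-invariant measure on $\Sph\cap E$ whose mass does not depend on $E$. This gives \eqref{eq:zonoid} up to a constant, which is determined by the case $\nu=\sigma$, $\varphi=1$.
\end{proof}

We use two affine isoperimetric inequalities, both written in functional form.

\begin{theorem}[Busemann--Petty centroid inequality, \cite{Pet61}]\label{thm:BP}
For every even $0\leq f\in L^1(\sigma)$,
\[
w_n(Z_f)\geq\Bigl(\int f^{\frac n{n+1}}\,d\sigma\Bigr)^{n+1}.
\]
\end{theorem}

For positive continuous $f$, let $M$ be the star body with radial function $f^{1/(n+1)}$. Then $|M|=|\B|\int f^{n/(n+1)}d\sigma$. The centroid body of $M$, normalized by $\Gamma\B=\B$, is $\Gamma M=(|\B|/|M|)Z_f$. The displayed inequality is therefore $|\Gamma M|\geq|M|$. It extends to general $f$ because both sides are continuous on $L^1(\sigma)$.

\begin{theorem}[Busemann--Straus \cite{BS60}, Grinberg \cite{Gri91}]\label{thm:BSG}
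Let $1\leq m\leq n-1$. For every $0\leq\varphi\in C(\Sph)$,
\[
\Bigl(\int_{G(n,m)}R\varphi(E)^n\,dE\Bigr)^{\frac1n}\leq\|\varphi\|_{n/m}.
\]
\end{theorem}

This is the inequality
\[
\int_{G(n,m)}\Bigl(\frac{|M\cap E|}{|\B\cap E|}\Bigr)^n dE\leq\Bigl(\frac{|M|}{|\B|}\Bigr)^m
\]
for the star-shaped set $M$ with radial function $\varphi^{1/m}$. It holds for all bounded Borel sets $M$; see \cite{Gar07}.

\section{Non-collapsing Estimates}\label{sec:noncollapsing}

In \cite{HI25} the bounds on the density of the area measure come from the equation. Here no bound is given in advance. We first obtain one from the explicit area measures of lower-dimensional balls (Subsection \ref{subsec:balls}). We then show that a bound on the density prevents collapse, in a form that is sharp at the ball (Subsection \ref{subsec:volume}).

\subsection{Averages of lower-dimensional balls}\label{subsec:balls}

The model case is a single ball.

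\begin{theorem}[\cite{GKW11}, Thm. 6.2; see also \cite{HI25}, Sec. 3.2]\label{thm:GKW}
Let $1\leq l,m\leq n-1$, $E\in G(n,m)$ and $D=\B\cap E$.
\begin{enumerate}[(i)]
\item If $m>l$, then $S_l(D,\cdot)$ has the density $c\,|P_Eu|^{-l}$, where $c=c(n,m,l)>0$.
\item If $m=l$, then $S_l(D,\cdot)$ is a positive multiple of $\sigma_{E^\perp}$.
\item If $m<l$, then $S_l(D,\cdot)=0$.
\end{enumerate}
\end{theorem}

Since $\Sph\cap E^\perp$ has codimension $m$ in $\Sph$,
\begin{equation}\label{eq:integrable}
\int|P_Eu|^{-p}\,d\sigma(u)<\infty\quad\text{for }p<m.
\end{equation}
So in case (i) the density belongs to $L^{n/(n-1)}(\sigma)$. The next lemma shows that this survives Minkowski averaging, with uniform constants.

\begin{lemma}\label{lem:density}
Let $1\leq l<m\leq n-1$ and $\nu\in\cM_m$. Then $w_l(Z_\nu)\geq c$, the measure $T_l\nu$ is absolutely continuous, and
\[
\|T_l\nu\|_{\frac n{n-1}}\leq C.
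\]
\end{lemma}

\begin{proof}
Write $\nu=\int\sigma_E\,d\rho(E)$. The zonoid $D_E:=Z_{\sigma_E}$ is a centered ball in $E$ whose radius depends only on $n$ and $m$, and
\[
h_{Z_\nu}=\int h_{D_E}\,d\rho(E).
\]
The number $w_l(D_E)$ is positive and independent of $E$. We approximate $\rho$ by finitely supported probability measures and use the concavity and continuity of $w_l^{1/l}$. This gives
\begin{equation}\label{eq:wl-lower}
w_l(Z_\nu)\geq w_l(D_E)\geq c.
\end{equation}

Set $p=ln/(n-1)$. Since $l\leq n-2$, we have $1<p<l+1\leq m$. Let $s_E$ be the density of $S_1(D_E,\cdot)$. By Theorem \ref{thm:GKW}(i) and \eqref{eq:integrable}, $A:=\|s_E\|_p$ is finite, and it is independent of $E$. We claim that
\begin{equation}\label{eq:dual-bound}
\int\varphi\,dS_l(Z_\nu,\cdot)\leq A^l\|\varphi\|_n\quad\text{for all }0\leq\varphi\in C(\Sph).
\end{equation}

Suppose first that $h_{Z_\nu}$ is smooth. The linearity of $S_1$ gives $H_1=\int s_E\,d\rho(E)$ almost everywhere. By Minkowski's integral inequality, $\|H_1\|_p\leq A$. The principal radii are nonnegative, so Maclaurin's inequality gives $H_l\leq H_1^l$. Hence
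\[
\|H_l\|_{\frac n{n-1}}\leq\|H_1\|_p^l\leq A^l,
\]
and \eqref{eq:dual-bound} follows from H\"older's inequality.

In general, average the rotations of $\nu$ against smooth probability densities on $SO(n)$ that concentrate at the identity. The resulting measures lie in $\cM_m$. The zonoids they generate have smooth support functions and converge to $Z_\nu$. By the weak continuity of $S_l$, \eqref{eq:dual-bound} holds for $Z_\nu$.

By duality, \eqref{eq:dual-bound} says that $S_l(Z_\nu,\cdot)$ has a density with $L^{n/(n-1)}$ norm at most $A^l$. Dividing by $w_l(Z_\nu)$ and using \eqref{eq:wl-lower} finishes the proof.
\end{proof}

\subsection{Lower bounds for intrinsic volumes}\label{subsec:volume}

\begin{lemma}\label{lem:volume}
Let $1<q<\infty$, and let $f\in L^q(\sigma)$ be an even probability density. Then
\begin{equation}\label{eq:volume}
w_l(Z_f)\geq\|f\|_q^{-\frac{q'(l-1)}{n-1}}\quad\text{for }1\leq l\leq n.
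\end{equation}
\end{lemma}

\begin{proof}
Put $a=n/(n+1)$. By H\"older's inequality,
\[
1=\int f\,d\sigma\leq\Bigl(\int f^a\,d\sigma\Bigr)^{\frac{q-1}{q-a}}\Bigl(\int f^q\,d\sigma\Bigr)^{\frac{1-a}{q-a}}.
\]
Since $1-a=1/(n+1)$, this and Theorem \ref{thm:BP} give
\[
w_n(Z_f)\geq\Bigl(\int f^a\,d\sigma\Bigr)^{n+1}\geq\Bigl(\int f^q\,d\sigma\Bigr)^{-\frac1{q-1}}=\|f\|_q^{-q'}.
\]
Now apply the first inequality in \eqref{eq:AF}, with $w_1(Z_f)=1$.
\end{proof}

\begin{remark}
Let $l<m$ and $\nu\in\cM_m$. By Lemmas \ref{lem:density} and \ref{lem:volume}, the origin-symmetric body $Z_{T_l\nu}\subset\alpha^{-1}\B$ has volume at least $c$. Its inradius is therefore bounded below by a dimensional constant, however degenerate $Z_\nu$ may be. For the next section it is essential that \eqref{eq:volume} contains no constant factor.
\end{remark}

\section{Contraction Estimates}\label{sec:contraction}

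In this section $f$ is an even probability density. Thus $\|f\|_q\geq1$ for $q>1$, with equality only if $f=1$. The idea of deriving a contraction of such quantities from an $L^p$--$L^q$ bound with constant one is familiar from information theory; see \cite{AG76}. Here the bound is Theorem \ref{thm:BSG}. The map $T_l$ is nonlinear, and its normalizing factor $w_l(Z_f)$ is controlled by Lemma \ref{lem:volume}.

\begin{proposition}\label{prop:Lq}
Let $1\leq l\leq n-1$, $\frac n{n-1}\leq q<\infty$ and $f\in L^q(\sigma)$. Then $T_lf$ is defined and absolutely continuous, and
\begin{equation}\label{eq:Lq}
\log\|T_lf\|_{n/l}\leq\frac{q'}n\Bigl(l+\frac{q'(l-1)}{n-1}\Bigr)\log\|f\|_q.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:volume}, $w:=w_l(Z_f)$ is positive. On $(\Sph)^l$ consider the probability measure $P$ and the function $F$ given by
\[
dP(v):=b_l\,[v]\,d\sigma^{\otimes l}(v),\qquad F(v):=\frac{f(v_1)\cdots f(v_l)}{w}.
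\]
By Lemma \ref{lem:zonoid},
\begin{equation}\label{eq:T-formula}
\int\varphi\,d(T_lf)=\int R\varphi(E_v)\,F(v)\,dP(v),\quad\varphi\in C(\Sph).
\end{equation}
The choice $\varphi=1$ shows that $\|F\|_{L^1(P)}=1$.

\emph{Step 1.} We apply \eqref{eq:zonoid} to the finite measure $f^q\sigma$, with $\varphi=1$, and use the second inequality in \eqref{eq:AF}:
\[
\int F^q\,dP=\frac{w_l(Z_{f^q})}{w^q}\leq\frac{w_1(Z_{f^q})^l}{w^q}=\frac{\|f\|_q^{ql}}{w^q}.
\]
Together with \eqref{eq:volume}, this gives
\begin{equation}\label{eq:step1}
\log\|F\|_{L^q(P)}\leq\Bigl(l+\frac{q'(l-1)}{n-1}\Bigr)\log\|f\|_q.
\end{equation}

\emph{Step 2.} Since $q\geq n/(n-1)$, the number $t=q'/n$ lies in $(0,1]$. It satisfies $\frac{n-1}n=(1-t)+\frac tq$. By H\"older's inequality,
\begin{equation}\label{eq:step2}
\|F\|_{L^{n/(n-1)}(P)}\leq\|F\|_{L^1(P)}^{1-t}\,\|F\|_{L^q(P)}^{t}=\|F\|_{L^q(P)}^{q'/n}.
\end{equation}

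\emph{Step 3.} The measure $P$ is invariant under simultaneous rotation of $v_1,\dots,v_l$. Hence its image under $v\mapsto E_v$ is the invariant probability measure on $G(n,n-l)$. For $\varphi\geq0$, we apply H\"older's inequality to \eqref{eq:T-formula} and then use Theorem \ref{thm:BSG} with $m=n-l$:
\[
\int\varphi\,d(T_lf)\leq\Bigl(\int_{G(n,n-l)}R\varphi(E)^n\,dE\Bigr)^{\frac1n}\|F\|_{L^{n/(n-1)}(P)}\leq\|\varphi\|_{\frac n{n-l}}\,\|F\|_{L^{n/(n-1)}(P)}.
\]
The exponent conjugate to $n/(n-l)$ is $n/l$. By duality, $T_lf$ has a density, and
\[
\|T_lf\|_{n/l}\leq\|F\|_{L^{n/(n-1)}(P)}.
\]
Combining this with \eqref{eq:step2} and \eqref{eq:step1} proves \eqref{eq:Lq}.
\end{proof}

From now on we write
\[
\theta:=1-\frac1{(n-1)^2}.
\]

\begin{theorem}\label{thm:contraction}
Let $i,j\geq1$, $i+j<n$ and $f\in L^{n/i}(\sigma)$. Then
\[
\log\|T_jf\|_{n/j}\leq\theta\,\log\|f\|_{n/i}.
\]
\end{theorem}

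\begin{proof}
We apply Proposition \ref{prop:Lq} with $l=j$ and $q=n/i$, so that $q'=n/(n-i)$. Since $n-i\geq j+1$, the coefficient in \eqref{eq:Lq} satisfies
\begin{align*}
\frac1{n-i}\Bigl(j+\frac{n(j-1)}{(n-i)(n-1)}\Bigr)&\leq\frac1{j+1}\Bigl(j+\frac{n(j-1)}{(j+1)(n-1)}\Bigr)\\
&=1-\frac{2n-j-1}{(j+1)^2(n-1)}.
\end{align*}
The last expression is at most $\theta$, because $2n-j-1\geq n-1$ and $j+1\leq n-1$.
\end{proof}

\section{Convergence and uniqueness}\label{sec:convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu_1$ be the even part of $S_j(K,\cdot)/w_j(K)$. By \eqref{eq:Pi}, $Z_{\nu_1}$ is a dilate of $\Pi_jK$. The set $K$ contains a $j$-dimensional ball. By monotonicity and Theorem \ref{thm:GKW}(ii), $\Pi_jK$ contains a ball of dimension $n-j>i$. Hence $w_i(Z_{\nu_1})>0$. Define
\[
\nu_{2N}:=T_i\nu_{2N-1},\qquad\nu_{2N+1}:=T_j\nu_{2N},\qquad N\geq1.
\]
By Lemma \ref{lem:zonoid}, $\nu_{2N}\in\cM_{n-i}$ and $\nu_{2N+1}\in\cM_{n-j}$. Since $n-i>j$ and $n-j>i$, Lemma \ref{lem:density} shows inductively that all these measures are defined. Moreover, $K_N=Z_{\nu_{2N}}$.

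Lemma \ref{lem:density}, applied to $\nu_2\in\cM_{n-i}$ with $l=j$, gives $\|\nu_3\|_{n/(n-1)}\leq C$. Proposition \ref{prop:Lq}, with $l=i$ and $q=n/(n-1)$, then gives $\log\|\nu_4\|_{n/i}\leq C$. The hypothesis of Theorem \ref{thm:contraction} is symmetric in $i$ and $j$, so we may apply it to $T_j$ and $T_i$ in turn. We obtain
\begin{equation}\label{eq:decay}
\log\|\nu_{2N}\|_{n/i}\leq C\theta^{2N}\quad\text{for }N\geq2.
\end{equation}

Let $f$ be the density of $\nu_{2N}$, where $N\geq2$, and let $q=n/i$. By Pinsker's inequality, and by Jensen's inequality for the probability measure $f\sigma$,
\[
\frac12\|f-1\|_1^2\leq\int f\log f\,d\sigma\leq\frac1{q-1}\log\int f^q\,d\sigma=q'\log\|f\|_q.
\]
Since $q'\leq n$, it follows from \eqref{eq:decay} that, for every $u\in\Sph$,
\[
|h_{K_N}(u)-1|=\frac1\alpha\Bigl|\int|\ip uv|\,(f(v)-1)\,d\sigma(v)\Bigr|\leq\frac1\alpha\|f-1\|_1\leq C\theta^N.
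\]
For $N=1$ we have $0\leq h_{K_1}\leq\alpha^{-1}$. This proves \eqref{eq:rate}.

Now suppose that $(\Pi_i\Pi_j)^NK$ is homothetic to $K$. The operators are translation invariant and homogeneous, so $K_{sN}=K_N$ for every integer $s\geq1$. Letting $s\to\infty$ in \eqref{eq:rate} gives $K_N=\B$. Hence $K$ is a ball.

Finally, let $i<n/2$. If $\Pi_i^NK$ is homothetic to $K$, then so is $\Pi_i^{2N}K$, and the case $j=i$ applies. Conversely, every ball is homothetic to its image under $\Pi_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Consider a box $Q=\sum_{s=1}^na_s[-e_s,e_s]$. For $I\subset\{1,\dots,n\}$, write $a_I=\prod_{s\in I}a_s$. By Lemma \ref{lem:zonoid} and \eqref{eq:Pi}, $h_{\Pi_lQ}(u)$ is a constant multiple of
\[
\sum_{|I|=l}a_I\Bigl(\sum_{s\notin I}u_s^2\Bigr)^{\frac12}.
\]
Up to dimensional factors, this equals $\sum_sa_s^*|u_s|$, where
\[
a_s^*:=\max\{a_I:\ |I|=l,\ s\notin I\}.
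\]

Let $0<\varepsilon<1$. Suppose that $m$ of the $a_s$ are equal to $1$ and the others are equal to $\varepsilon$, where $1\leq m\leq l\leq n-1$. Then
\[
a_s^*=\varepsilon^{l-m+1}\quad\text{if }a_s=1,\qquad a_s^*=\varepsilon^{l-m}\quad\text{if }a_s=\varepsilon.
\]
Hence $cQ^*\subset\varepsilon^{m-l}\,\Pi_lQ\subset CQ^*$, where $Q^*$ is obtained from $Q$ by exchanging the values $1$ and $\varepsilon$.

Choose $m=j$. The preceding observation applies to $\Pi_jQ$. It also applies to $\Pi_iQ^*$, because $Q^*$ has $n-j\leq i$ long sides. By monotonicity, homogeneity and induction on $N$, a dilate of $(\Pi_i\Pi_j)^NQ$ lies between $c_NQ$ and $C_NQ$, where $c_N$ and $C_N$ do not depend on $\varepsilon$. The ratio of its circumradius to its inradius is at least $c_N/(C_N\varepsilon)$. Letting $\varepsilon\to0$ proves the first claim.

If $i+j=n$ and $E\in G(n,j)$, then by Theorem \ref{thm:GKW}(ii) the set $\Pi_j(\B\cap E)$ is a ball in $E^\perp$. For the same reason, its image under $\Pi_i$ is a ball in $E$.
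\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ineq}]
We use the class reduction argument of Schneider \cite{Sch87} and Lutwak \cite{Lut90}. The functional
\[
\Psi_{i,j}(K):=\frac{w_{j+1}(\Pi_iK)^{\frac1{j+1}}}{w_{i+1}(K)^{\frac i{i+1}}}
\]
is continuous on convex bodies and invariant under homotheties, and $\Psi_{i,j}(\B)=1$. Put $L=\Pi_iK$, which is again a convex body. By \eqref{eq:Pi}, Fubini's theorem and \eqref{eq:Minkowski},
\begin{equation}\label{eq:reduction}
w_{j+1}(L)=\int h_{\Pi_iK}\,dS_j(L,\cdot)=\int h_{\Pi_jL}\,dS_i(K,\cdot)\geq w_{i+1}(K)^{\frac i{i+1}}\,w_{i+1}(\Pi_jL)^{\frac1{i+1}}.
\end{equation}
This is the inequality $\Psi_{i,j}(K)\geq\Psi_{j,i}(L)$. Repeating it with $i$ and $j$ exchanged, we find
\[
\Psi_{i,j}(K)\geq\Psi_{j,i}(\Pi_iK)\geq\Psi_{i,j}\bigl((\Pi_j\Pi_i)^NK\bigr)\quad\text{for all }N\geq1.
\]
By Theorem \ref{thm:main}, the right-hand side tends to $1$ as $N\to\infty$. Thus $\Psi_{i,j}(K)\geq1$.

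If $\Psi_{i,j}(K)=1$, then equality holds in \eqref{eq:reduction}. By the equality case of \eqref{eq:Minkowski}, $K$ is homothetic to $\Pi_j\Pi_iK$. Theorem \ref{thm:main} then shows that $K$ is a ball.
\end{proof}

\end{document}
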